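# Canonical bases for quantum supergroups of basic type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct canonical bases (global crystal bases) for parabolic Verma modules and dominant irreducible highest weight modules over quantum superalgebras. The construction covers the types $\mathfrak{gl}(m|n)$, $\mathfrak{osp}(k|2n)$ with $k\ge2$, $G(3)$, $F(4)$, and $D(2,1;\alpha)$ with $\alpha$ rational. It also applies to diagrams with an arbitrary symmetrizable Kac–Moody head. The bases have an intrinsic characterization and lift connected crystal bases. They are all induced by one basis of a semiregular module, which replaces the negative half $U^-$. We show that this replacement is necessary in general.

## 1. Introduction

The negative half of a quantum group has a canonical basis. It induces a basis of every integrable highest weight module, and reduces at $q=0$ to the crystal base [Ka1, Lu]. For superalgebras with an isotropic simple root, only parts of this theory were known.

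**Known crystal bases.** Benkart, Kang and Kashiwara treated polynomial $\mathfrak{gl}(m|n)$-modules [BKK]. Suzuki treated certain modules of types $B(N,1)$ and $D(N,1)$; see [Su], also for earlier work on $D(2,1;\alpha)$. Kwon treated Kac modules [Kw1] and orthosymplectic oscillator modules [Kw2]. Jang, Kwon and Uruno treated orthosymplectic parabolic Verma modules [JKU2], and $U^-$ in types $\mathfrak{gl}$ and $\mathfrak{osp}$ [JKU1, JKU3]. The paper [JKU3] also proves that the crystal bases of parabolic Verma modules and oscillator modules are compatible. All these results concern $q=0$.

**Known canonical bases.** Clark, Hill and Wang settled the case without isotropic simple roots [CHW1]. They also constructed canonical bases of $U^-$ for $\mathfrak{gl}(m|1)$ and $\mathfrak{osp}(2|2n)$ [CHW2]. For $\mathfrak{gl}(m|1)$, compatibility with modules was proved in [DG, Cl].

For general $\mathfrak{gl}(m|n)$ there are Kazhdan–Lusztig bases of Schur superalgebras [DR] and bar-invariant bases of $U^-$ [CHW2, DG]. The latter are not almost orthonormal, and they depend on a PBW order. Clark [Cl] traced the difficulty to the opposite parameters $q$ and $q^{-1}$ of the two even factors. He left open both a uniform construction and the test case $\mathfrak{gl}(2|2)$.

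**What is new.**

- Theorem A constructs canonical bases and connected crystal bases of modules, uniformly in all the types above. In particular, it lifts the crystal bases of parabolic Verma and oscillator modules, together with their compatibility, from $q=0$ to generic $q$.
- Theorem B obtains all these bases from one basis of a semiregular module $S$. For $G(3)$, $F(4)$, $D(2,1;\alpha)$ and $\mathfrak{osp}(k|2)$ we have $S=U^-$, so the Kashiwara–Lusztig theorem holds in its classical form.
- Proposition C shows that when $S\ne U^-$, no basis of $U^-$ can play this role.

We do not treat diagrams with several isotropic nodes, or arbitrary finite-dimensional irreducible modules. Outside type $A$, our dominant irreducible modules are in general infinite-dimensional.

**Method.** We prove a quantum form of super duality and transport the canonical basis of an ordinary Kac–Moody quantum group through it. Super duality at $q=1$ is developed in [CLW, CKW], and a Schur–Weyl approach in quantum affine type $A$ appears in [KL]. The mixture of lower and upper crystal bases comes from [BKK]. The use of almost orthonormality comes from [Lu, Ch. 14], and the semiregular module from [Ar].

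## 2. Setting and results

Let $\Bbbk=\mathbb Q(q)$, ordered so that $q$ is a positive infinitesimal. Let $\mathcal A=\mathbb Z[q^{\pm1}]$, and let $A_0\subset\Bbbk$ be the ring of functions regular at $0$. Put $[r]_z=(z^r-z^{-r})/(z-z^{-1})$.

### 2.1 The algebras

Fix the following data:

- a finite set $H$, the *head*, with a generalized Cartan matrix $(c_{ij})$ symmetrized by positive integers $d_i$;
- positive integers $d$ and $n$;
- integers $\theta_i\ge0$ for $i\in H$, with $\theta_i$ divisible by $d$ and by $d_i$.

Let $Y$ be the lattice with basis $\alpha_i,\Lambda_i$ $(i\in H)$, $\beta,\Lambda_0$. Give it the symmetric form
$$(\alpha_i|\alpha_j)=d_ic_{ij},\quad(\alpha_i|\beta)=-\theta_i,\quad(\beta|\beta)=(\Lambda_0|\beta)=d,\quad(\Lambda_i|\alpha_i)=d_i,$$
with all other products of basis vectors zero. The *tail* is $T=\{1,\dots,n-1\}$. Put $I=H\sqcup\{0\}\sqcup T$ and
$$X=Y\oplus\bigoplus_{a=1}^n\mathbb Z\delta_a,\qquad\alpha_0=\beta-\delta_1,\qquad\alpha_a=\delta_a-\delta_{a+1}\quad(a\in T).$$
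Set $v=q^d$ and $p=-v^{-1}$. Define a bicharacter of $X$ by
$$\chi\Big(y+\sum\nu_a\delta_a,\ y'+\sum\nu'_a\delta_a\Big)=q^{(y|y')}\,p^{\sum\nu_a\nu'_a},\qquad\chi_{ij}=\chi(\alpha_i,\alpha_j).$$
Then $\chi_{00}=vp=-1$, so $0$ is the isotropic node.

Put $q_i=q^{d_i}$ for $i\in H$, and $q_i=v$ otherwise. Put $\pi_i=p$ for $i\in T$, and $\pi_i=q_i$ otherwise. In all cases $\pi_i-\pi_i^{-1}=q_i-q_i^{-1}$.

The algebra $U=U^-U^0U^+$ has generators $e_i,f_i$ $(i\in I)$ and $k_\xi$ $(\xi\in X)$, where $U^0$ is the group algebra of $X$. With $k_i=k_{\alpha_i}$, the relations are
$$k_\xi e_ik_{-\xi}=\chi(\xi,\alpha_i)e_i,\quad k_\xi f_ik_{-\xi}=\chi(\xi,\alpha_i)^{-1}f_i,\quad e_if_j-f_je_i=\delta_{ij}\frac{k_i-k_i^{-1}}{q_i-q_i^{-1}},$$
together with the Serre-type relations. We take the latter in Lusztig's form: $U^\pm$ is the free algebra modulo the radical of the standard pairing. Thus only scalars in $U^-$ are killed by all the operators $e_i'$ defined by
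$$e_i'(1)=0,\qquad e_i'f_j=\chi_{ij}^{-1}f_je_i'+\delta_{ij}.$$
This is the sign-twisted version of Yamane's quantum superalgebra [Ya] used in [JKU2, §2.2].

The bar involution of $U^-$ fixes the $f_i$ and inverts $q$. The $\mathcal A$-algebra $U^-_{\mathcal A}$ is generated by $f_0$ and the $f_i^{(r)}=f_i^r/[r]_{q_i}!$ for $i\ne0$. The elements $e_a,f_a,k_{\pm\delta_a}$ generate a subalgebra $U_T=U_p(\mathfrak{gl}_n)$.

The basic types arise as follows.

| Type | Head | Other data |
|---|---|---|
| $\mathfrak{gl}(m\vert n)$ | $A_{m-1}$ | $d=1$ |
| $\mathfrak{osp}(2m+1\vert2n)$ | $B_m$ | $d=2$ |
| $\mathfrak{osp}(2n\vert2m)$ | $C_m$ | $d=1$ |
| $\mathfrak{osp}(2m\vert2n)$, $m\ge2$ | $D_m$ | $d=1$ |
| $G(3)$, $F(4)$ | $G_2$, $B_3$ | $n=d=1$; $\theta_i=d_i=1$ at the short node, $\theta_i=0$ elsewhere |
| $D(2,1;a/b)$, $a,b>0$ | $A_1\times A_1$ | $n=d=1$; $\theta_i=d_i$, equal to $a$ and $b$ |

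In the first four rows, $\beta$ pairs with the head roots as the last even coordinate vector does. Every $D(2,1;\alpha)$ with rational $\alpha\ne0,-1$ is isomorphic to one with $\alpha>0$.

### 2.2 The modules

Let $T\subset J\subset I$. Call a weight
$$\lambda=\sum_{i\in H}\lambda_i\Lambda_i+\ell\Lambda_0+\sum_a\mu_a\delta_a$$
*$J$-dominant* if the following hold:

- $\mu$ is a partition;
- $\lambda_i\ge0$ for $i\in J\cap H$;
- if $0\in J$, then $\mu$ has at most $\ell$ nonzero parts.

Let $V_J(\lambda)$ be the irreducible highest weight module of the Levi subalgebra attached to $J$. Let
$$P_J(\lambda)=U^-\otimes_{U_J^-}V_J(\lambda)$$
be the parabolic Verma module, with highest weight vector $w_\lambda$. Its bar involution is $\overline{xw_\lambda}=\bar xw_\lambda$.

The modules $V(\lambda)=P_I(\lambda)$ are irreducible. They include the polynomial modules of [BKK] and the oscillator modules of [Kw2]. Other choices of $J$ give the modules $P(\lambda)$ of [JKU2] and, up to a one-dimensional twist, the integral Kac modules of $\mathfrak{gl}(m|n)$.

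On $P_J(\lambda)$ define
$$f_i^*=\pi_i^{-1}k_ie_i\quad(i\in J),\qquad f_i^*=(1-\pi_i^2)^{-1}e_i'\otimes1\quad(i\notin J).$$
Put $z_i=1$ for $i\in J$ and $z_i=0$ otherwise. Then
$$f_i^*f_j-\chi_{ij}^{-1}f_jf_i^*=\delta_{ij}\,\frac{1-z_ik_i^2}{1-\pi_i^2}.\tag{R}$$
By Lemma 1 below, there is a unique symmetric form with $(w_\lambda,w_\lambda)=1$ for which $f_i^*$ is adjoint to $f_i$.

A basis is *almost orthonormal* if $(b,b')\in\delta_{bb'}+qA_0$. A subspace is *based* if it is spanned by a subset of the basis under discussion.

Let $D$ be the graded dual of $U_T^-$, with action $(xg)(y)=g(yx)$. Let $\mathbf B^*\subset D$ be dual to the canonical basis of $U_p(\mathfrak{gl}_n)^-$. A lowest weight vector $w$ of $V_T(\lambda)$ defines a $U_T^-$-linear embedding
$$\jmath:V_T(\lambda)\to D,\qquad\jmath(x)(y)=\text{the coefficient of }w\text{ in }yx.$$
Its image is the annihilator of $\sum_af_a^{\mu_{n-a}-\mu_{n-a+1}+1}U_T^-$, which is based. The preimage $\mathbf B^{\rm up}$ of $\mathbf B^*$ is the upper global basis [Ka2]. Scale $w$ so that $w_\lambda\in\mathbf B^{\rm up}$, and set
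$$P_J(\lambda)_{\mathcal A}=U^-_{\mathcal A}\,\mathbf B^{\rm up}.$$

### 2.3 Kashiwara operators

We use the operators of [JKU2, JKU3]. For $i\neq0$, let $x$ be a weight vector with $f_i^*x=0$. The operators $\tilde f_i$ and $\tilde e_i$ move one step forward and backward along the following string, giving $0$ beyond its ends.

- For $i\in H$, the string consists of the nonzero vectors $f_i^{(r)}x$.
- For $i\in T$, with $k_ix=p^lx$, it consists of $x^{\langle r\rangle}=v^{r(l-r)}f_i^{(r)}x$ for $0\le r\le l$.

At the isotropic node, $\tilde f_0=f_0$ and $\tilde e_0=f_0^*$.

A *crystal base* is a pair $(L,B)$. Here $L$ is a graded $A_0$-lattice stable under these operators, and $B$ is a homogeneous signed basis of $L/qL$. The operators must send $B$ into $B\cup\{0\}$, with $\tilde f_ib=\pm b'$ if and only if $\tilde e_ib'=\pm b$.

### 2.4 Results

**Theorem A.** *Let $\lambda$ be $J$-dominant and $P=P_J(\lambda)$. Then $P$ has a basis $\mathbf B=\mathbf B_J(\lambda)$ of weight vectors with the following properties.*

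1. *$\mathbf B$ is an almost orthonormal $\mathcal A$-basis of $P_{\mathcal A}$, and*
$$\pm\mathbf B=\{x\in P_{\mathcal A}:\ \bar x=x,\ (x,x)\in1+qA_0\}.$$
2. *The subspaces $f_i^rP$ $(i\in H)$ and $\ker f_a^r$ $(a\in T)$ are based, and $f_0\mathbf B\subset\mathbf B\cup\{0\}$. If $d_i=d$ for all $i\in H$, then the $f_i^{(r)}$ with $i\in H$ have matrix entries in $\mathbb N[q^{\pm1}]$.*
3. *If $J\subset J'$ and $\lambda$ is $J'$-dominant, then the projection $P_J(\lambda)\to P_{J'}(\lambda)$ has based kernel. It maps the remaining basis vectors bijectively onto $\mathbf B_{J'}(\lambda)$.*
4. *The lattice $L=A_0\mathbf B$ and the image of $\pm\mathbf B$ form a crystal base. Its crystal is connected, and it is the only crystal base of $P$ up to a scalar.*

Define the *semiregular module* and its integral form by
$$S=U^-\otimes_{U_T^-}D,\qquad S_{\mathcal A}=U^-_{\mathcal A}\,\mathbf B^*.$$
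Its bar involution is $\overline{x\otimes b}=\bar x\otimes b$ for $b\in\mathbf B^*$. Lemma 1 identifies $S$ with $P_T(0)\otimes D$. Give $S$ the tensor product form, declaring $\mathbf B^*$ orthonormal.

**Theorem B.** *There is an almost orthonormal $\mathcal A$-basis $\mathbf B(\infty)$ of $S_{\mathcal A}$ such that*
$$\pm\mathbf B(\infty)=\{x\in S_{\mathcal A}:\ \bar x=x,\ (x,x)\in1+qA_0\}.$$
*For every $J$-dominant $\lambda$, the $U^-$-linear maps*
$$S\hookleftarrow P_T(\lambda)\twoheadrightarrow P_J(\lambda)$$
*exhibit $P_J(\lambda)$ as a based subquotient of $S$. The induced signed basis is $\pm\mathbf B_J(\lambda)$.*

*If $n=1$, then $S=U^-$ with Lusztig's form. In that case the nonzero vectors $bw_\lambda$, for $b\in\mathbf B(\infty)$, form the canonical basis of each $P_J(\lambda)$, up to signs.*

**Proposition C.** *If $n\ge2$, no homogeneous basis of $U^-$ makes the kernels of all the maps $U^-\to V(\lambda)$, with $\lambda$ $I$-dominant, based.*

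## 3. Preliminaries

A *$J$-module* is an $X$-graded space with operators $f_i,f_i^*$ of degrees $-\alpha_i,\alpha_i$ satisfying (R). It is also required to carry a nondegenerate symmetric form, with orthogonal weight spaces, for which $f_i$ and $f_i^*$ are adjoint. We call a form with this adjointness property *contravariant*.

**Lemma 1.**

*(a) $P_J(\lambda)$ is a $J$-module.*

*(b) A $J$-module generated under the $f_i$ by a nonzero vector $w$ of weight $\lambda$ is isomorphic to $P_J(\lambda)$ via $w\mapsto w_\lambda$. The two forms differ by the factor $(w,w)$.*

*(c) For every $U_T^-$-module $V$ there is a natural identification $U^-\otimes_{U_T^-}V=P_T(0)\otimes V$. For $V=V_T(\lambda)$ it is an isometry.*

*Proof.* Define $e_i''$ like $e_i'$, with $\chi_{ij}$ in place of $\chi_{ij}^{-1}$. For $x\in U^-$,
$$e_ix-xe_i=\frac{k_ie_i''(x)-k_i^{-1}e_i'(x)}{q_i-q_i^{-1}}.$$
Put $\mathcal N=\bigcap_{j\in J}\ker e_j''$. On each weight space, $e_j''$ is a nonzero multiple of the right skew-derivation. So $\mathcal N$ is the algebra of coinvariants of the braided Hopf projection $U^-\to U_J^-$. Multiplication $\mathcal N\otimes U_J^-\to U^-$ is therefore bijective [Ra], and $P_J(\lambda)=\mathcal N\otimes V_J(\lambda)$.

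The algebra $\mathcal N$ contains $f_i$ for $i\notin J$. It is stable under all $e_i'$, and under $\operatorname{ad}f_j:x\mapsto f_jx-k_jxk_j^{-1}f_j$ for $j\in J$. For $i\notin J$, the operators $f_i,f_i^*$ act on the factor $\mathcal N$ alone. For $j\in J$ and $x\in\mathcal N$ of weight $\xi$,
$$\begin{aligned}f_j(x\otimes m)&=(\operatorname{ad}f_j)x\otimes m+\chi(\alpha_j,\xi)\,x\otimes f_jm,\\ f_j^*(x\otimes m)&=(1-\pi_j^2)^{-1}e_j'x\otimes m+\chi(\alpha_j,\xi)\,x\otimes f_j^*m.\end{aligned}\tag{1}$$

The relations (R) are preserved by the anti-involution $f_i\leftrightarrow f_i^*$. So Shapovalov's construction gives a symmetric contravariant form. To prove that it is nondegenerate, it suffices to show that a weight vector killed by all $f_i^*$ is a multiple of $w_\lambda$.

Write such a vector as $\sum x_s\otimes m_s$, with $x_s\neq0$ and the $m_s$ independent weight vectors. Choose $m_s$ of minimal weight. By (1), $e_i'x_s=0$ for all $i$, so $x_s$ is a scalar. By its weight, the vector then lies in $1\otimes V_J(\lambda)$. Irreducibility of $V_J(\lambda)$ proves (a).

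In (b), the relations (R) determine the inner products of monomials applied to $w$, up to the factor $(w,w)$. By nondegeneracy, these inner products determine all linear relations among the monomials.

For (c), take $J=T$ and identify $\mathcal N$ with $P_T(0)$. By (1), the tensor product form is contravariant. ∎

**Lemma 2** (cf. [Lu, §14.2]). *Let $\mathbf B$ be a homogeneous almost orthonormal basis of a space with finite-dimensional orthogonal weight spaces. Put $L=A_0\mathbf B$, and write $\equiv$ for congruence modulo $qL$.*

*(a) The form is positive definite. Moreover $x\in L$ if and only if $(x,x)\in A_0$, and $x\in qL$ if and only if $(x,x)\in qA_0$. In particular, orthogonal projections preserve $L$.*

*(b) Let $W$ be based. The projection of $b\in\mathbf B\setminus W$ to $W^\perp$ is congruent to $b$. Each element of $L\cap W^\perp$ is congruent to a combination of $\mathbf B\setminus W$.*

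*(c) Suppose $\mathbf B$ is bar-invariant. A bar-invariant $x\in\mathcal A\mathbf B\cap L$ lies in $\mathbb Z\mathbf B$. If also $(x,x)|_{q=0}\le1$, then $x\in\pm\mathbf B\cup\{0\}$.*

*Proof.* If $x\in q^s(\sum c_bb+qL)$ with $c_b\in\mathbb Q$, then $(x,x)\in q^{2s}(\sum c_b^2+qA_0)$. This gives (a). For $x\in L$, the coefficient of $b$ in $x$ is congruent to $(x,b)$, which gives (b). Part (c) holds because a bar-invariant element of $\mathbb Z[q]$ is constant. ∎

### The even algebra

Replace $(p,n)$ by $(v,\infty)$ in §2.1, and mark the resulting objects with a tilde. Now $\chi_{00}=v^2$. The algebra $\widetilde U$ is the ordinary quantum group of a symmetrizable Kac–Moody algebra with an $A_\infty$ tail; this uses the divisibility assumptions on $\theta_i$. Its integral form includes the divided powers of $f_0$. Relation (R) and Lemma 1 hold unchanged. Infinite rank causes no difficulty, since each weight space involves finitely many simple roots.

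From now on fix a $J$-dominant $\lambda$. Obtain $\tilde\lambda$ by replacing $\mu$ with its transpose $\mu'$. This weight is dominant for $\widetilde J=J\cup\widetilde T$, because $\langle h_0,\tilde\lambda\rangle=\ell-\mu'_1$. Put
$$M=\widetilde P_{\widetilde J}(\tilde\lambda)=\widetilde U^-\Big/\sum_{j\in\widetilde J}\widetilde U^-f_j^{\langle h_j,\tilde\lambda\rangle+1}.$$
We use three consequences of [Ka1] and [Lu, §§14.3, 14.4, 19.3].

**(K1)** The left ideal above is based for the canonical basis of $\widetilde U^-$. The nonzero images form a bar-invariant $\mathcal A$-basis $\widetilde{\mathbf B}$ of $M_{\mathcal A}=\widetilde U^-_{\mathcal A}w_{\tilde\lambda}$. If the Cartan matrix is symmetric, the $f_i^{(r)}$ have matrix entries in $\mathbb N[q^{\pm1}]$.

**(K2)** For each node $i$, every $f_i^rM$ is based. For a basis vector $b\notin f_iM$,
$$f_i^{(r)}b\in b_r+f_i^{r+1}M,$$
where $b_r$ is zero or a basis vector in $f_i^rM\setminus f_i^{r+1}M$. Each basis vector equals $b_r$ for exactly one pair $(b,r)$.

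This is known for $\widetilde U^-$. It passes to any quotient by a based $f_i$-stable subspace.

**(K3)** $\widetilde{\mathbf B}$ is almost orthonormal.

This is known for $J=I$. In general, apply that case to $\tilde\lambda+s\sum_{i\notin J}\Lambda_i$ and let $s\to\infty$. In each degree, the set of surviving basis vectors stabilizes to that of $M$. By (R), their inner products converge $q$-adically to those in $M$, because $k_i^2\to0$ for $i\notin J$.

## 4. The transposition functor

The next definitions apply to both $U_T$ and $\widetilde U_T$, with the respective value of $p$.

Let $E$ be the vector representation, with orthonormal basis $u_a$ and $f_au_a=u_{a+1}$. On tensor products, $f_a$ and $f_a^*$ act by
$$f_a\otimes1+k_a\otimes f_a,\qquad f_a^*\otimes1+k_a\otimes f_a^*.$$
So tensor product forms are contravariant. Define a self-adjoint module endomorphism of $E\otimes E$ by
$$R(u_a\otimes u_b)=\begin{cases}u_b\otimes u_a&a<b,\\p^{-1}u_a\otimes u_a&a=b,\\u_b\otimes u_a+(p^{-1}-p)\,u_a\otimes u_b&a>b.\end{cases}$$
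For both values of $p$ it satisfies $(R-v^{-1})(R+v)=0$. Hence the same Hecke algebra $\mathcal H_t=\langle R_1,\dots,R_{t-1}\rangle$ acts on $E^{\otimes t}$ and on $\widetilde E^{\otimes t}$.

Write $u_\nu$ for the weakly increasing pure tensor of weight $\nu$, and put $\omega_t=\delta_1+\dots+\delta_t$. A module is *polynomial* if it is a direct sum of summands of tensor powers. Subscripts $\nu$ and $\omega_t$ refer to tail weights; the $Y$-grading is carried along unchanged.

By Schur–Weyl duality [Ji], polynomial modules are semisimple and $\operatorname{End}(\widetilde E^{\otimes t})=\mathcal H_t$. Let $N$ be a polynomial $\widetilde U_T$-module. Each $m\in N_{\omega_t}$ determines a unique homomorphism $\phi_m:\widetilde E^{\otimes t}\to N$ with $\phi_m(u_{\omega_t})=m$. Precomposition makes $N_{\omega_t}$ a right $\mathcal H_t$-module. Evaluating on $u_{\omega_t}$ gives
$$m(R_a+v)=f_ae_am.\tag{2}$$

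Define
$$\Phi(N)=\bigoplus_tN_{\omega_t}\otimes_{\mathcal H_t}E^{\otimes t}.$$
This functor is exact. It sends $\widetilde E^{\otimes t}$ to $E^{\otimes t}$, and $R$ to $R$. It is monoidal: tensoring homomorphisms gives a natural map $\Phi(N)\otimes\Phi(N')\to\Phi(N\otimes N')$, which is bijective for tensor powers and hence always. The two eigenvalues of $R$ exchange roles on the two sides. Therefore $\Phi$ sends the irreducible module of highest weight $\mu'$ to that of highest weight $\mu$.

Suppose $N$ has a positive definite contravariant form. Since $\phi_m^*\phi_{m'}\in\mathcal H_t$, we can define a symmetric contravariant form on $\Phi(N)$ by
$$(m\otimes u,\ m'\otimes u')=\big(u,\ (\phi_m^*\phi_{m'})u'\big).$$
It is immediate from this formula that $\Phi$ respects tensor product forms and that $\Phi(g^*)=\Phi(g)^*$.

Let $\nu\in\mathbb N^n$ have sum $t$, and write $[m,\nu]=m\otimes u_\nu$. Let $\Sigma_\nu$ be the set of $a$ such that factors $a$ and $a+1$ of $u_\nu$ agree. Put
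$$W_\nu=N_{\omega_t}\cap\sum_{a\in\Sigma_\nu}f_aN.$$

**Lemma 3.** *The map $m\mapsto[m,\nu]$ identifies $N_{\omega_t}/W_\nu$ with $\Phi(N)_\nu$. The orthogonal projection $\mathrm{pr}$ onto $W_\nu^\perp$ is given by an element of $\mathcal H_t$ depending only on $\nu$. There is $c_\nu\in1+qA_0$ such that*
$$([m,\nu],[m',\nu])=c_\nu\,(\mathrm{pr}\,m,\ \mathrm{pr}\,m').\tag{3}$$

*Proof.* Since $p^{-1}=-v$, we have
$$(E^{\otimes t})_\nu=\mathcal H_t\Big/\sum_{a\in\Sigma_\nu}\mathcal H_t(R_a+v).$$
The operator $e_a$ is surjective from $\mathfrak{sl}_2$-weight $0$ to weight $2$. So (2) gives the first claim.

Write $\phi_m^*\phi_{m'}=\sum_wh_wR_w$ in the standard basis of $\mathcal H_t$. The vectors $R_wu_{\omega_t}$ are orthonormal, so $h_w=(mR_w,m')$. Also $(u_\nu,R_wu_\nu)$ equals $(-v)^{\ell(w)}$ for $w$ in the Young subgroup $\mathfrak S_\nu$, and is zero otherwise. The left side of (3) is therefore $(my_\nu,m')$, where
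$$y_\nu=\sum_{w\in\mathfrak S_\nu}(-v)^{\ell(w)}R_w.$$
The element $y_\nu$ kills $W_\nu$. On $W_\nu^\perp$, each $R_a$ with $a\in\Sigma_\nu$ acts by $-v$. So $y_\nu$ acts there by $c_\nu=\sum_{w\in\mathfrak S_\nu}v^{2\ell(w)}$. ∎

## 5. Quantum super duality

On either side, put $x_1=f_0$ and $x_{a+1}=f_ax_a-p\,x_af_a$. In $\widetilde U$, the Serre relations show that the $x_a$ span a copy of $\widetilde E$ under the adjoint action of $\widetilde U_T$. Hence
$$F:\widetilde E\otimes M\to M,\qquad F(u_a\otimes m)=x_am,$$
is $\widetilde U_T$-linear. So are $f_i$ and $f_i^*$ for $i\in H$. Moreover
$$M=\widetilde U_T^-w_{\tilde\lambda}+\sum_{i\in H}f_iM+\operatorname{im}F,\tag{4}$$
since the right side contains $w_{\tilde\lambda}$ and is stable under $\widetilde U^-$. Induction on the $Y$-degree now shows that $M$ is polynomial. In particular $\widetilde E\otimes M$ has finite-dimensional weight spaces, so the adjoint $F^*$ exists.

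On either side, let $\iota$ denote the map $m\mapsto u_1\otimes m$. Define operators on the $U_T$-module $\Phi(M)$ by
$$f_i=\Phi(f_i)\quad(i\in H),\qquad f_0=\Phi(F)\,\iota,$$
and let $f_i^*,f_0^*$ be their adjoints. By $U_T$-linearity, $\Phi(F)(u_a\otimes m)=x_am$.

**Proposition 4.** *With these operators, $\Phi(M)\cong P_J(\lambda)$.*

*Proof.* The form on $\Phi(M)$ is positive definite by (K3) and Lemma 3. We verify (R). The relations for $(i,j)$ and $(j,i)$ are adjoint, so one of each pair suffices. Those with $i,j\ne0$ follow from functoriality.

For $a\in T$, linearity of $\Phi(F)$ gives
$$f_a^*f_0=\chi(\alpha_a,\delta_1)f_0f_a^*=\chi_{a0}^{-1}f_0f_a^*.$$

For $i\in H$, the homomorphisms $f_i^*F$ and $\chi_{i0}^{-1}F(1\otimes f_i^*)$ agree on $\iota M$. This subspace generates $\widetilde E\otimes M$ under the $f_a$, so they are equal. Applying $\Phi$ and composing with $\iota$ gives the relation for $(i,0)$.

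It remains to treat $(0,0)$. Put $\tau=R_t\cdots R_1\in\mathcal H_{t+1}$. The element $\tau^*\tau=R_1\cdots R_tR_t\cdots R_1$ commutes with $R_2,\dots,R_t$. On either side it therefore defines a natural endomorphism $\Omega$ of $E\otimes N$ for polynomial $N$, and $\Phi(\Omega)=\Omega$. For $u$ of weight $\nu$ we have $\tau(u_1\otimes u)=p^{-\nu_1}u\otimes u_1$. Hence
$$\iota^*\Omega\iota=k_{\delta_1}^{-2}.$$

Consider the following endomorphism of $\widetilde E\otimes M$:
$$G=F^*F-v^{-1}(1\otimes F)(R\otimes1)(1\otimes F^*)-\frac{1-z_0k_\beta^2\,\Omega}{1-v^2}.$$
The endomorphism $\Phi(G)$ is given by the same formula, with $\Phi(F)$ in place of $F$. The first factor of $R(u_1\otimes u_a)$ is $u_1$ only for $a=1$, and then the coefficient is $p^{-1}$. Thus both $\iota^*G\iota$ and $\iota^*\Phi(G)\iota$ are given, with the respective value of $p$, by
$$f_0^*f_0-(vp)^{-1}f_0f_0^*-\frac{1-z_0k_{\alpha_0}^2}{1-v^2}.\tag{5}$$
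Since $\chi_{00}=vp$, the vanishing of (5) is exactly the relation for $(0,0)$. It holds on $M$, so $\iota^*G\iota=0$.

We claim that $G=0$. Let $x,y$ be monomials in the tail generators $f_a$, and let $m,m'\in M$ be weight vectors. Move $y$ across the form, and reorder $y^*x$ using (R). This expresses $(Gx\iota m,\ y\iota m')$ as a combination of terms
$$(G\,y_1^*\iota m,\ y_2^*\iota m'),$$
with $y_1,y_2$ monomials in the $f_a$. The $f_a^*$ preserve $\iota M$, so all these terms vanish. Since $\iota M$ generates, $G=0$. Hence $\Phi(G)=0$, and (5) vanishes on $\Phi(M)$.

Thus $\Phi(M)$ is a $J$-module. Applying $\Phi$ to (4) shows that it is generated under the $f_i$ by $\Phi(\widetilde U_T^-w_{\tilde\lambda})=V_T(\lambda)$. So it is generated by one vector of weight $\lambda$, and Lemma 1(b) applies. ∎

## 6. The canonical basis

Define
$$\mathbf B=\Big\{[b,\nu]\ :\ \nu\in\mathbb N^n,\quad b\in\widetilde{\mathbf B}\cap M_{\omega_{|\nu|}},\quad b\notin f_aM\text{ for all }a\in\Sigma_\nu\Big\}.\tag{6}$$
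By (K2), each $W_\nu$ is based. By (K3), Lemma 2(b) and Lemma 3, $\mathbf B$ is an almost orthonormal basis of $\Phi(M)$.

Identify $\Phi(M)$ with $P$ by sending the element of $\mathbf B$ of weight $\lambda$ to $w_\lambda$. This rescales the form by an element of $1+qA_0$, which is harmless. Put $L=A_0\mathbf B$.

Applying $\Phi$ to the projections between the even modules, and using (K1), proves **Theorem A(3)**. The positivity statement in A(2) also follows from (K1).

### 6.1 The isotropic node

In $\widetilde E^{\otimes t}$ we have $u_2\otimes\dots\otimes u_{t+1}=f_1f_2\cdots f_t\,u_{\omega_t}$. Hence $F(1\otimes\phi_m)$ sends $u_{\omega_{t+1}}$ to $f_0f_1\cdots f_tm$. This gives
$$f_0[m,\nu]=[f_0f_1\cdots f_t\,m,\ \nu+\delta_1],\qquad t=|\nu|.\tag{7}$$

Take $m\in\widetilde{\mathbf B}$. Each $f_j$ on the right of (7) acts on a vector whose $\delta_{j+1}$-coordinate is zero. All tail coordinates of weights of $M$ are nonnegative. So $f_jM$ vanishes in the source weight, and $f_j^2M$ vanishes in the target weight.

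By (K2), each step sends basis vectors to basis vectors or zero, injectively on those it does not kill. The same is then true of $f_0$ acting on $\mathbf B$. By almost orthonormality, $f_0^*$ preserves $L$, and its matrix modulo $q$ is the transpose of that of $f_0$. This proves the crystal axioms at the node $0$.

### 6.2 Bar-invariance and integrality

Define an antilinear involution $\psi$ of $E^{\otimes t}$ by $\psi(hu_\nu)=\bar hu_\nu$, where $\overline{R_a}=R_a^{-1}$. It commutes with each $f_a$. Indeed, if $r=\nu_a\ge1$, then
$$[r-1]_p!\,f_au_\nu=\sum_{w\in\mathfrak S_r}p^{\binom r2-\ell(w)}R_w\,u_{\nu-\alpha_a},$$
where $\mathfrak S_r$ permutes the positions of the letter $a$ in $u_\nu$. The Hecke symmetrizer on the right is bar-invariant.

The elements $R_a+v$ are bar-invariant. By (2), the map $m\otimes u\mapsto\bar m\otimes\psi(u)$ is therefore well defined on $\Phi(M)$. It fixes $\mathbf B$. It commutes with every $f_i$, using (7) for $i=0$. So it is the bar involution of $P$.

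By (2), $M_{\mathcal A}\cap M_{\omega_t}$ is stable under the $R_a$. Hence $\mathcal A\mathbf B$ is spanned by the vectors $m\otimes u$, with $m\in M_{\mathcal A}$ and $u$ a tensor of basis vectors. Together with (7), this shows that $\mathcal A\mathbf B$ is stable under $U^-_{\mathcal A}$.

### 6.3 Head nodes

Let $i\in H$. Each $P_\nu$ is a quotient of $M_{\omega_t}$ by a based $f_i$-stable subspace. So (K2) holds for $f_i$ acting on $(P,\mathbf B)$.

By (R) and positivity, there is an orthogonal decomposition $P=\bigoplus_rf_i^r\ker f_i^*$. For $b\in\mathbf B\setminus f_iP$, let $x_b$ be the projection of $b$ to $\ker f_i^*$. Then $f_i^{(r)}x_b$ lies in $b_r+f_i^{r+1}P$ and is orthogonal to $f_i^{r+1}P$. It is therefore zero if $b_r=0$. Otherwise it is congruent to $b_r$, by Lemma 2(b).

Thus the nonzero vectors $f_i^{(r)}x_b$ form an $A_0$-basis of $L$ congruent to $\mathbf B$. This proves the crystal axioms at $i$.

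### 6.4 Tail nodes

Let $a\in T$ and write $f=f_a$. For $x$ as in §2.3, relation (R) gives
$$(f^{(r)}x,f^{(r)}x)=(x,x)\prod_{s=1}^r\frac{1-p^{2(l-s+1)}}{1-p^{2s}}\ \in\ v^{-2r(l-r)}(1+qA_0)\,(x,x).$$
So all the vectors $x^{\langle r\rangle}$ have the same norm up to factors in $1+qA_0$. Also
$$f^{(l-r)}x^{\langle r\rangle}=v^{r(l-r)}\begin{bmatrix}l\\r\end{bmatrix}_vx^{\langle l\rangle}\ \in\ (1+qA_0)\,x^{\langle l\rangle}.\tag{8}$$

Fix a weight $\xi$. Decompose $P_\xi=\bigoplus_sP_\xi^s$ orthogonally, where $P_\xi^s$ is spanned by the $x^{\langle r\rangle}$ with $l-r=s$. We show by descending induction on $s$ that $P_\xi\cap\ker f^s=\bigoplus_{s'<s}P_\xi^{s'}$ is based. This is clear for large $s$.

Suppose $P_\xi\cap\ker f^{s+1}$ is based. Let $b$ be a basis vector in it, with component $b^s\in P_\xi^s$. The vector $f^{(s)}b=f^{(s)}b^s$ is bar-invariant and lies in $\mathcal A\mathbf B$. Its norm is congruent to $(b^s,b^s)$, and $(b^s,b^s)\le(b,b)$. Lemma 2(c) leaves two possibilities:

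- $f^{(s)}b=0$;
- $f^{(s)}b\in\pm\mathbf B$ and $b\equiv b^s$.

The components $b^s$ in the second case are linearly independent. Hence the vectors in the first case span $P_\xi\cap\ker f^s$, which completes the induction.

The components $b^s$ in the second case form a basis of $P_\xi^s$. If this space is nonzero, $f^{(s)}$ maps it bijectively onto $P^0_{\xi-s\alpha_a}$. So the vectors $f^{(s)}b$ are, up to sign, exactly the basis vectors $c$ of that space, each occurring once. By (8), $b\equiv\pm\tilde e_a^sc$.

Thus the nonzero vectors $\tilde e_a^sc$, for $c\in\mathbf B\cap\ker f$, form an $A_0$-basis of $L$ congruent to $\mathbf B$ up to signs. This proves the crystal axioms at $a$, and completes **Theorem A(2)**. It also shows that
$$\tilde f_ab\equiv0\ \Longrightarrow\ f_ab=0\qquad(b\in\mathbf B).\tag{9}$$

### 6.5 Identification of the integral form

Put $\mathbf B^{\rm top}=\mathbf B\cap V_T(\lambda)$.

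**Lemma 5.** $\pm\mathbf B^{\rm top}=\pm\mathbf B^{\rm up}$.

*Proof.* Define $\jmath$ using the lowest element of $\mathbf B^{\rm top}$, and put $\mathbf C=\jmath^{-1}(\mathbf B^*)$. This basis is bar-invariant. By §6.2, $\mathcal A\mathbf B^{\rm top}\subset\mathcal A\mathbf C$.

We prove equality by induction upward from the lowest weight. If it fails in some higher weight, there is a nonzero $x=\sum c_bb\in\mathcal A\mathbf C$ with every nonzero $c_b$ outside $\mathcal A$. Choose $a$ and $s\ge1$ with $f_a^sx\ne0$ and $f_a^{s+1}x=0$. By §6.4, the nonzero coefficients of $f_a^{(s)}x$ are among the $\pm c_b$. But $f_a^{(s)}x\in\mathcal A\mathbf C$, which contradicts the induction hypothesis.

In each weight space, the transition determinant between the two bases is thus a bar-invariant unit of $\mathcal A$. So it is $\pm1$.

The basis $\mathbf C$ is dual to the ordinary canonical basis of an irreducible $U_p(\mathfrak{gl}_n)$-module. On that module take the Shapovalov form, for which $e_a$ and $f_a$ are adjoint. In each weight, the Gram matrix of the canonical basis is a power of $p$ times $1+O(p)$. It is bar-invariant, so it is also a power of $p$ times $1+O(p^{-1})$.

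Our form is proportional, on each weight space, to the dual of this form. Since $p^{-1}=-v$, the Gram matrix of $\mathbf C$ is $c(1+O(q))$ for a scalar $c>0$. Comparing determinants gives $c\in1+qA_0$. By Lemma 2(c), $\mathbf C\subset\pm\mathbf B^{\rm top}$. In particular $\mathbf C$ contains $\pm w_\lambda$, so $\pm\mathbf C=\pm\mathbf B^{\rm up}$. ∎

It follows that $P_{\mathcal A}\subset\mathcal A\mathbf B$. We prove the reverse inclusion by induction on the $Y$-degree. Lemma 5 handles the top degree.

In any other degree, $M_{\mathcal A}$ is spanned by vectors $yf_i^{(r)}m$. Here $y$ is a monomial in tail divided powers, $i\in H\cup\{0\}$, $r\ge1$ and $m\in M_{\mathcal A}$. If $i\in H$, then $y$ commutes with $f_i$, and the induction hypothesis applies.

If $i=0$, the integral PBW theorem in type $A$ writes $yf_0^{(r)}$ as an $\mathcal A$-combination of products $x_1^{(r_1)}x_2^{(r_2)}\cdots y'$. Here $\sum r_a=r$, and $y'$ is an integral element of $\widetilde U_T^-$. In tail weight $\omega_t$, only terms with all $r_a\le1$ contribute. So it suffices to treat $[x_am',\nu]$ with $m'\in M_{\mathcal A}$ of tail weight $\omega_t-\delta_a$.

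Put $m''=e_{t-1}\cdots e_am'\in M_{\mathcal A}\cap M_{\omega_{t-1}}$, so that $m'=f_a\cdots f_{t-1}m''$. Evaluating on $u_{\omega_t}$ gives
$$\phi_{x_am'}=F\,(1\otimes\phi_{m''})\,R_1\cdots R_{a-1}.$$
Hence $[x_am',\nu]$ lies in $\sum_{c=1}^nx_c\,\mathcal A\mathbf B$. Since $x_c\in U^-_{\mathcal A}$, the induction is complete.

Therefore $P_{\mathcal A}=\mathcal A\mathbf B$, and Lemma 2(c) gives **Theorem A(1)**.

## 7. Connectedness and uniqueness

Put $K=T\cup\{0\}$. The *head degree* of a weight $\lambda-\sum n_i\alpha_i$ is $\sum_{i\in H}n_i$.

The part of $P$ of any fixed head degree is finite-dimensional. Indeed, $U_T$ acts locally finitely, and $U_K^-$ is a finitely generated right $U_T^-$-module by the PBW theorem for $\mathfrak{gl}(1|n)$. The claim follows by induction on the head degree.

**Step 1.** *Every basis vector is joined, by arrows with colors in $K$, to a basis vector $b^+$ that is congruent to a weight vector $x$ with $f_j^*x=0$ for all $j\in K$.*

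Apply operators $\tilde f_j$ with $j\in K$ for as long as possible. By §6.1 and (9), the process ends at a basis vector $c$ with $f_jc=0$ for all $j\in K$. Call such a vector *terminal*.

Let $N_c$ be the span of all monomials in the $f_j^*$, $j\in K$, applied to $c$. By (R), it is stable under the $f_j$ with $j\in K$. It is therefore stable under the corresponding Kashiwara operators.

A vector of $N_c$ killed by all these $f_j$ is orthogonal to $\sum_jf_j^*N_c$, so it is a multiple of $c$. It follows that the sum of the $N_c$ is direct. Indeed, a nonzero kernel of $\bigoplus_cN_c\to P$ would contain a nonzero vector killed by all these $f_j$. That would be a linear relation among the terminal vectors.

Let $C_c\subset\mathbf B$ consist of the vertices reached from $c$ by the $\tilde e_j$, $j\in K$. Each is congruent to a vector of $N_c\cap L$, and the sets $C_c$ cover $\mathbf B$. For every weight $\xi$,
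$$\dim P_\xi\le\sum_c|C_c\cap P_\xi|\le\sum_c\dim(N_c)_\xi\le\dim P_\xi.$$
Equality holds throughout. So $C_c$ contains an element whose weight is maximal among the weights of $N_c$. This is the required $b^+$.

**Step 2.** *If $b^+\neq w_\lambda$, then $b^+\in f_iP$ for some $i\in H$.*

In head degree zero, $x$ is killed by every $f_i^*$, so $b^+=w_\lambda$. Assume the head degree is positive.

In $M$, let $Z$ be the part of $\ker F^*$ of positive head degree, and let $W=\sum_{i\in H}f_iM$. Let $g:Z\to W^\perp$ be the orthogonal projection, which is $\widetilde U_T$-linear. We claim that
$$(gz,gz)\le q\,(z,z)\qquad(z\in Z).\tag{10}$$

Both sides are contravariant forms. So it suffices to check (10) on homogeneous $\widetilde U_T$-highest weight vectors $z$. Scale $z$ to lie in $\widetilde L\setminus q\widetilde L$, where $\widetilde L=A_0\widetilde{\mathbf B}$.

This $z$ is orthogonal to the based subspace $\sum_{j\notin H}f_jM$. By Lemma 2(b), it is congruent to a combination of basis vectors outside that subspace. Every basis vector other than $w_{\tilde\lambda}$ lies in some $f_iM$, so these vectors lie in $W$. Thus $gz\in q\widetilde L$, which proves (10).

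By Lemma 3, inequality (10) also holds for $\Phi(g)$ on $\Phi(Z)$. Our vector $x$ is orthogonal to $\operatorname{im}\Phi(F)\subset\sum_{j\in K}f_jP$, so $x\in\Phi(Z)$. Hence $\Phi(g)x\in qL$, and
$$b^+\equiv x-\Phi(g)x\in\Phi(W)=\sum_{i\in H}f_iP.$$
Each $f_iP$ is based, so $b^+$ lies in one of them.

**Conclusion.** If $b^+\ne w_\lambda$, Step 2 and §6.3 give an arrow joining $b^+$ to a vertex of smaller head degree. By induction, the crystal is connected.

Let $(L',B')$ be another crystal base, scaled to agree with ours in weight $\lambda$. By connectedness and Nakayama's lemma, $L$ is generated from $w_\lambda$ by the Kashiwara operators. So $L\subset L'$.

Arrows are reversible, so the map $L/qL\to L'/qL'$ sends each vertex to a vertex. It is injective on vertices modulo sign: a path taking one of two vertices with the same image to $w_\lambda$ takes the other there too. The map is therefore bijective in each weight, and the two crystal bases coincide. This proves **Theorem A(4)**. ∎

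## 8. The semiregular module

*Proof of Theorem B.* For a partition $\mu$ with at most $n$ parts, put
$$S_\mu=U^-\otimes_{U_T^-}\jmath V_T(\mu)\subset S.$$
For any $\lambda$ with tail part $\mu$, the map $1\otimes\jmath$ identifies $P_T(\lambda)$ with $S_\mu$. It commutes with the bar involutions. It carries $P_T(\lambda)_{\mathcal A}$ onto
$$S_{\mu,\mathcal A}=U^-_{\mathcal A}\,\big(\mathbf B^*\cap\jmath V_T(\mu)\big).$$

There are two forms on $S_\mu$, one from $S$ and one from $P_T(\lambda)$. By Lemmas 1(c) and 5, both make $\mathbf B_T(0)\otimes\mathbf B^{\rm up}$ almost orthonormal. So they define the same lattice and agree on it modulo $q$. Hence $\mathbf B_T(\lambda)$ is almost orthonormal for the form of $S$, and with that form
$$\pm\mathbf B_T(\lambda)=\{x\in S_{\mu,\mathcal A}:\ \bar x=x,\ (x,x)\in1+qA_0\}.\tag{11}$$

As the differences $\mu_a-\mu_{a+1}$ grow, the subspaces $\jmath V_T(\mu)$ increase and exhaust $D$. Thus $S_{\mathcal A}$ is the directed union of the $S_{\mu,\mathcal A}$. By (11), their signed bases are nested. The union is the required $\pm\mathbf B(\infty)$.

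Theorem A(3) gives the statement about subquotients. If $n=1$, then $D=\Bbbk$ and $S=P_\emptyset(0)=U^-$. ∎

*Proof of Proposition C.* Take $\lambda=\Lambda_0+r\delta_1$ with $r\ge1$, which is $I$-dominant. Write $w=w_\lambda$ and $[r]=[r]_p$. The defining relations give
$$\begin{aligned}e_1f_0f_1w&=[r]f_0w,&\qquad e_1f_1f_0w&=[r+1]f_0w,\\ e_0f_0f_1w&=[r]f_1w,&e_0f_1f_0w&=[r+1]f_1w.\end{aligned}$$
Put $s_r=[r+1]f_0f_1-[r]f_1f_0$. Then $s_rw$ is killed by every $e_i$, so it vanishes in $V(\lambda)$. The same formulas show that $f_1f_0w\ne0$.

The space $U^-_{-\alpha_0-\alpha_1}$ is two-dimensional, since $\chi_{01}^2\ne1$. The kernel of $U^-\to V(\lambda)$ meets it in the line $\Bbbk s_r$. These lines are pairwise distinct, whereas a basis of a plane makes only two lines based. ∎

A related failure for $\mathfrak{gl}(2|1)$ was observed in [CHW2].

**Example.** For the weight $\lambda$ just used, the canonical basis of $P_T(\lambda)$ in weight $\lambda-\alpha_0-\alpha_1$ is, up to signs,
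$$\frac{f_0f_1w}{[r]}=x_1\otimes w',\qquad\frac{s_rw}{[r]}=-x_2\otimes w+p^{-r}x_1\otimes w',\qquad\text{where }w'=\frac{f_1w}{[r]}.$$
Both vectors satisfy the conditions of Theorem A(1). The second spans the kernel of the map to $V(\lambda)$ in this weight. As $r$ varies, these kernel vectors lie in different degrees of $S$, which is how $S$ avoids the obstruction in $U^-$.
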